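\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\inv}{inv}
\newcommand{\mat}[4]{\begin{pmatrix} #1 & #2 \\ #3 & #4 \end{pmatrix}}
\def\bchi{\boldsymbol{\chi}}
\def\GL{\mathbf{GL}}
\def\N{\mathrm{N}}
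\def\T{\mathbf{T}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\PP{\mathbf{P}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\ft{\mathfrak{t}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\cY{\mathcal{Y}}

\begin{document}

\title{On Eisenstein Quotients of Hilbert Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{}
\footnote{2020 \emph{Mathematics Subject Classification}: Primary 11F41, 11R23; Secondary 11F33, 11F80.}
\footnote{\emph{Key words and phrases}: Eisenstein ideal, Hilbert modular forms, Iwasawa modules, Sharifi's conjecture.}

\begin{abstract}
We determine the Eisenstein quotient of the module of ordinary $\Lambda$-adic Hilbert cusp forms over a totally real field of degree $d \ge 2$. Under elementary hypotheses on the character, and with no hypothesis on class groups, it is the $d$th symmetric power of the unramified Iwasawa module. This is the analogue over totally real fields of the isomorphism in Sharifi's conjecture. We prove similar formulas for definite quaternion algebras and Shimura curves; over quadratic and cubic fields these produce the Iwasawa module itself. We deduce that the Eisenstein cuspidal Hecke algebra is Gorenstein if and only if the corresponding component of the class group is cyclic.
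\end{abstract}

\tableofcontents

\section{Introduction}

Fix a totally real field $F$ of degree $d \ge 2$, an odd prime $p$, and a totally odd character $\chi$ of $G_F$ of order prime to $p$. Let $\cS$ be the Eisenstein component of the module of ordinary $\Lambda$-adic Hilbert cusp forms of character $\chi$. Write $\T$ for its Hecke algebra and $I \subset \T$ for the Eisenstein ideal. Let $X$ be the $\chi^{-1}$-component of the unramified Iwasawa module of the CM field $H$ cut out by $\chi$. Ribet's method \cite{ribet}, \cite{wiles} compares these objects through one element of $\Lambda$: the constant term of an Eisenstein series measures its congruences with cusp forms, and also generates the characteristic ideal of $X$. In this paper we compare the modules themselves. We show that
\[ \cS/I\cS \cong \Sym^d_\Lambda X. \]

For $F = \Q$ this comparison has a long history. Harder--Pink \cite{hp} and Kurihara \cite{kurihara} showed that $X$ is cyclic if $\T$ is Gorenstein. Sharifi \cite{sharifi} conjectured that two explicit maps are mutually inverse isomorphisms between $X$ and the Eisenstein quotient of the minus part of the cohomology of modular curves. By work of Ohta, that minus part is isomorphic to $\cS$. Results on the conjecture were obtained by Fukaya--Kato \cite{fk}, by Wake--Wang-Erickson \cite{wwe} assuming Greenberg's conjecture, and by Ohta \cite{ohta}; see the survey \cite{survey}. For $F \neq \Q$, the known results compute characteristic ideals, Fitting ideals and congruence modules \cite{wiles}, \cite{dk}, \cite{shih}. We know of no earlier determination of $\cS/I\cS$ in terms of $X$ in that setting.

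The formula has concrete consequences. It shows exactly when $\T$ is Gorenstein, and it gives the Cohen--Macaulay type of $\T$ in terms of the rank of a class group. Its quaternionic version computes multiplicities at Eisenstein maximal ideals for Shimura curves. Over a real quadratic field it gives a presentation of a component of a tame kernel $K_2(\cO_L)$ by Brandt matrices.

With $\omega$ the Teichm\"uller character, we assume throughout that
\begin{itemize}
\item[(H1)] for each prime $\fp \mid p$, the restriction of $\chi$ to $G_\fp$ is neither $1$ nor $\omega$;
\item[(H2)] $\chi$ is not a power of $\omega$, and the characters $\chi^2$ and $\omega^2$ of $G_F$ are nontrivial.
\end{itemize}
For example, these hold if $\chi$ has order greater than $2$, the prime $p \ge 5$ is unramified in $H$, and $\chi(\fp) \neq 1$ for all $\fp \mid p$. We do not assume the conjectures of Greenberg or Leopoldt, or the vanishing of any $\mu$-invariant. On the other hand, our isomorphisms are not canonical, and we do not construct an analogue of Sharifi's explicit map by cup products of cyclotomic units.

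\bigskip

Here is the plan of the paper, together with precise statements. In \S\ref{s:def} we define a graded ring $\cD = \cD_\emptyset$ that parametrizes ordinary lifts of $1 \oplus \chi$. Its part of degree $1$ is the universal version of the module of upper right entries in Ribet's method. The Eisenstein quotient of its part of degree $j \ge 0$ is $\Sym^j X$. We will identify $\cS$ with the part of degree $d$, and so obtain our main result.

\begin{ithm} \label{t:1}
There is an isomorphism of $\Lambda$-modules $\cS/I\cS \cong \Sym^d_\Lambda X$.
\end{ithm}

In \S\ref{s:forms} we recall what we need about modular forms. Let $B$ be a quaternion algebra over $F$ that is split at all finite places and at no more than one real place. It defines a tower of finite sets if $d$ is even and a tower of Shimura curves if $d$ is odd. Let $M$ be the Eisenstein component of the ordinary $\Lambda$-adic cohomology of this tower. For odd $d$, complex conjugation splits $M$ as $M^+ \oplus M^-$.

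\begin{ithm} \label{t:2}
If $d$ is even, then $M/IM \cong \Sym_\Lambda^{d/2} X$. If $d$ is odd, then
\[ M^\pm/IM^\pm \cong \Sym_\Lambda^{(d \pm 1)/2} X. \]
In particular, $X \cong M/IM$ if $d = 2$, and $X \cong M^-/IM^-$ if $d=3$.
\end{ithm}

The new arithmetic input is in \S\ref{s:primes}. Taylor--Wiles primes cannot kill the dual Selmer groups of $\chi$ and $\chi^{-1}$, so the relations that these groups impose survive patching. We show that the primes can be chosen to make the relations \emph{generic}. They become $Pb = 0$ and $P'c = 0$, where $P, P'$ are matrices of independent variables and $b, c$ are vectors of independent variables. The choice is made by prescribing Frobenius elements in Heisenberg extensions, as in the theory of R\'edei symbols.

In \S\ref{s:ring} we compute the canonical module and the divisor class group of the cuspidal part of this generic ring, using Kempf's method \cite{kempf}. In \S\ref{s:patching} we patch, following Taylor--Wiles \cite{tw} and Diamond \cite{diamond}. The idea of determining a self-dual patched module from a divisor class group is due to Manning \cite{manning}. Besides Theorems~\ref{t:1} and~\ref{t:2}, we obtain the following. Let $O$ be the coefficient ring, and let $r$ be the minimal number of generators of $(\Cl(H) \otimes O)^{\chi^{-1}}$.

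\begin{ithm} \label{t:3}
Suppose that $r \ge 1$. Then $\T/I \cong \Lambda/\chr(X)$, and $\T$ is Cohen--Macaulay of type $\binom{r+d-1}{d}$. The ring $\T$ is Gorenstein if and only if $r = 1$, and in that case it is a complete intersection.
\end{ithm}

Specializing Theorem~\ref{t:2} to weight $2$ gives a statement at finite level.

\begin{ithm} \label{t:4}
Let $F$ be real quadratic. Let $\psi$ be a totally even character of $G_F$ of conductor $\fn$, cutting out the field $L$. Let $p \ge 5$ be unramified in $L$ and prime to $[L:F]$, and suppose that $\psi(\fp) \neq 1$ for all $\fp \mid p$. Consider the $O$-valued weight $2$ forms on $B^*$ of level $\fn p$ and character $\psi$. Their quotient by the operators $T_\fl - 1 - \psi(\fl)\N\fl$ for $\fl \nmid \fn p$ and $U_v - 1$ for $v \mid \fn p$ is isomorphic to $(K_2(\cO_L) \otimes O)^{\psi^{-1}}$.
\end{ithm}

Along the way we identify $\T$ with a deformation ring. Modularity theorems for residually reducible representations go back to Skinner--Wiles \cite{sw}, and Taylor--Wiles primes are also used for this purpose in recent work of Dotto--Thorne \cite{dt}. The shape of our answer was suggested by the principle that automorphic forms are governed by dualizing sheaves on stacks of Galois representations \cite{egh}.

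\section{Deformation rings} \label{s:def}

\subsection{Notation}

Let $O$ be the ring of integers of a finite extension of $\Q_p$ containing the values of $\chi$, with uniformizer $\varpi$ and residue field $\F$. Let $\fn$ be the prime-to-$p$ part of the conductor of $\chi$. Let $S$ be the set of places dividing $\fn p \infty$, and let $G_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$. The $p$-adic cyclotomic character is denoted $\epsilon$.

Let $F_\infty/F$ be the cyclotomic $\Z_p$-extension, with group $\Gamma$ and topological generator $\gamma$. Put $\Lambda = O[[\Gamma]]$, and let
\[ \bchi \colon G_F \longrightarrow \Lambda^* \]
be the product of $\chi$ and the tautological character. Let $X_\infty$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $H_\infty = HF_\infty$. We define
\[ X = X_\infty \otimes_{\Z_p[[\Gal(H_\infty/F)]]} \Lambda, \]
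where $\Gal(H_\infty/F)$ acts on $\Lambda$ through $\bchi^{-1}$. By Iwasawa's theorem, $X$ is a finitely generated torsion $\Lambda$-module.

\subsection{Selmer groups}

For a $G_S$-module $N$, write $H^1(N) = H^1(G_S, N)$. Let $H^1_0(N)$ be the subgroup of classes that are trivial at every $\fp \mid p$. We will use four $\F$-vector spaces:
\begin{align*}
V &= H^1_0(\F(\chi^{-1})), & W &= H^1(\F(\chi\omega)), \\
V' &= H^1(\F(\chi)), & W' &= H^1_0(\F(\chi^{-1}\omega)).
\end{align*}
All four characters are ramified at each $v \mid \fn$, so their local cohomology at such $v$ vanishes.

\begin{lemma} \label{l:selmer}
\begin{itemize}
\item[(1)] For a finite $\Lambda$-module $N$ we have $\Hom_\Lambda(X, N) = H^1_0(N(\bchi^{-1}))$. Moreover, $X/(\gamma - 1)X \cong (\Cl(H) \otimes O)^{\chi^{-1}}$.
\item[(2)] We have $\dim V = \dim W = r$. If $t = \dim W'$ and $s = \dim V'$, then $s = t + d$.
\end{itemize}
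\end{lemma}

\begin{proof}
The cohomology of an abelian group acting by a residually nontrivial character vanishes. Applying this to $\Gal(H_\infty/F)$ identifies $H^1(N(\bchi^{-1}))$ with a group of equivariant homomorphisms on $G_{H_\infty}$. These are unramified away from $p$. The maximal unramified extension of a completion of $H_\infty$ above $\fp$ is abelian over $F_\fp$. By (H1), a class is therefore trivial at $\fp$ exactly when its homomorphism is unramified above $\fp$. This proves the first statement of (1). The same argument applies with $H$ in place of $H_\infty$, and the second statement follows.

For (2) we use the Greenberg--Wiles formula \cite[(8.7.9)]{nsw}. The global terms vanish by (H2), and the archimedean terms vanish because $\chi$ is totally odd. By (H1), the term at $\fp$ is $0$ for the pair $(V, W)$, and it is $\dim H^1(G_\fp, \F(\chi)) = [F_\fp : \Q_p]$ for the pair $(V', W')$.
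\end{proof}

\subsection{A graded deformation ring}

Let $\cG$ be the Galois group over $F$ of the maximal pro-$p$ extension of $H$. By the Schur--Zassenhaus theorem we may fix a subgroup $\Delta \subset \cG$ mapping isomorphically to $\Gal(H/F)$, and every subgroup of order prime to $p$ is conjugate into $\Delta$. For each place $v$, we may therefore choose a decomposition group $\cG_v$ such that $\cG_v$ and $\cG_v \cap \Delta$ have the same image in $\Gal(H/F)$.

Each class in $V$ or $V'$ is represented by a unique cocycle on $\cG$ that vanishes on $\Delta$. We always use this representative. For a class in $V$ it vanishes on each $\cG_\fp$, because $\chi$ is nontrivial on $\cG_\fp \cap \Delta$.

An \emph{auxiliary set} is a finite set $Q$ of primes $\fq \notin S$ with $\N\fq \equiv 1 \pmod{p}$ and $\chi(\fq) \neq 1$.

\begin{definition} \label{d:ring}
For an auxiliary set $Q$, let $\cD_Q$ be the complete local noetherian $\Lambda$-algebra with residue field $\F$ that is universal for continuous homomorphisms
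\[ \rho = \mat{a}{b}{c}{a'} \colon \cG \longrightarrow \GL_2(A) \]
with the following properties:
\begin{itemize}
\item $\det \rho = \bchi$, and both $\rho \bmod \fm_A$ and $\rho|_\Delta$ equal $\mathrm{diag}(1, \chi)$;
\item the restriction of $\rho$ to $G_H$ is unramified outside $p$ and $Q$;
\item for each $\fp \mid p$, the function $b$ vanishes on $\cG_\fp$ and the character $a|_{\cG_\fp}$ is unramified.
\end{itemize}
We write $\cD = \cD_\emptyset$.
\end{definition}

Give $b(g)$ degree $1$, give $c(g)$ degree $-1$, and give $a(g)$ and $a'(g)$ degree $0$. The equations expressing multiplicativity and the conditions above are homogeneous. Hence $\cD_Q$ is an inverse limit of graded rings, and we write $\cD_{Q,j}$ for its part of degree $j$. The ring $\cD_{Q,0}$ is topologically generated over $\Lambda$ by the $a(g)$, since
\begin{equation} \label{e:bc}
a'(g) = \bchi(g)a(g^{-1}), \qquad b(g)c(h) = a(gh) - a(g)a(h).
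\end{equation}

Let $\ft_Q$ be the space of homomorphisms $G_F \to \F$ unramified outside $Q$. Over the dual numbers, $b/a'$ and $c/a$ are cocycles vanishing on $\Delta$, and $a - 1$ is a homomorphism. Moreover $H^1(G_\fq, \F(\chi^{\pm 1})) = 0$ for $\fq \in Q$. The cotangent space of $\cD_Q/\fm_\Lambda\cD_Q$ is therefore
\begin{equation} \label{e:cotangent}
V^\vee \oplus \ft_Q^\vee \oplus (V')^\vee, \qquad \text{in degrees } 1, \ 0, \ -1.
\end{equation}
Fix bases $x_1, \dotsc, x_r$ of $V$ and $x'_1, \dotsc, x'_s$ of $V'$. Let $b_i$ and $c_i$ be $O$-linear combinations of the $b(g)$ and of the $c(g)$, respectively, that lift the dual bases. They generate $\cD_{Q,1}$ and $\cD_{Q,-1}$ over $\cD_{Q,0}$.

\subsection{The Eisenstein quotient}

Let $J \subset \cD_0$ be the ideal generated by the elements $a(g) - 1$.

\begin{lemma} \label{l:sym}
For $j \ge 0$ we have $\cD_j/J\cD_j \cong \Sym^j_\Lambda X$.
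\end{lemma}

\begin{proof}
By (\ref{e:bc}), all products $b(g)c(h)$ lie in $J$. Setting $c = 0$ in $\cD/J\cD$ therefore changes nothing in degrees $j \ge 0$. The resulting ring classifies the $\rho$ with $a = 1$, $c = 0$ and $a' = \bchi$. For artinian $A$, the cocycle $b/\bchi$ identifies these with $H^1_0(\fm_A(\bchi^{-1})) = \Hom_\Lambda(X, \fm_A)$. The ring is thus the completed symmetric algebra of $X$, with $X$ in degree $1$.
\end{proof}

\section{Hilbert and quaternionic modular forms} \label{s:forms}

\subsection{$\Lambda$-adic cusp forms}

We use ordinary $\Lambda$-adic cusp forms of tame level $\fn$ in the sense of Wiles \cite{wilesrep}. They are normalized so that a point of $\Lambda$ sending $\bchi$ to $\theta\epsilon^{k-1}$, with $\theta$ of finite order, corresponds to weight $k$ and nebentypus $\theta$. Their Hecke algebra is generated over $\Lambda$ by the $T_\fl$ for $\fl \nmid \fn p$ and the $U_v$ for $v \mid \fn p$. The Eisenstein ideal $I$ is generated by
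\[ T_\fl - 1 - \bchi(\fl) \quad (\fl \nmid \fn p), \qquad U_v - 1 \quad (v \mid \fn p). \]
We write $\cS$ and $\T$ for the localizations of the module of cusp forms and of its Hecke algebra at $\fm = (I, \fm_\Lambda)$. They are zero if $\fm$ is the unit ideal.

We use the following facts from \cite{hida} and \cite{wilesrep}. The module $\cS$ is finite and torsion-free over $\Lambda$. Every classical ordinary eigenform of weight at least $2$ belongs to a $\Lambda$-adic family. At all but finitely many points of weight $2$, the specialization of $\cS$ spans the corresponding space of classical forms. Finally, the first Fourier coefficient gives
\begin{equation} \label{e:duality}
\cS \cong \Hom_\Lambda(\T, \Lambda).
\end{equation}

\begin{prop} \label{p:nonzero}
If $r \ge 1$, then $\T \neq 0$.
\end{prop}

\begin{proof}
Choose a prime $\fl \notin S$ of large residue characteristic with $\chi\omega(\fl) \neq 1$. By \cite[Theorem 1.2]{dk}, the number $(1 - \chi(\fl)\N\fl)L(\chi, 0)$ annihilates $(\Cl(H) \otimes O)^{\chi^{-1}}$. Hence $\varpi$ divides $L(\chi, 0)$. By the Deligne--Ribet congruences \cite{dr}, it divides $L(\chi, 1-k)$ for every $k > 1$ with $k \equiv 1 \pmod{p-1}$.

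Let $\fc$ be the conductor of $\chi$, and consider the Eisenstein series $E = E_k(1, \chi)$ of level $\fc$. By \cite[Theorem 2]{dkconst}, each normalized constant term of $E$ is either zero or a unit times $L(\chi, 1-k)$. For large $k$, every $O$-valued system of constant terms of character $\chi$ at the $p$-unramified cusps is attained by a form over $O$ of character $\chi$ \cite[Theorem 1]{silliman}. There is thus such a form $G$ for which $E - L(\chi, 1-k)G$ vanishes at these cusps. Its ordinary projection at the primes dividing both $p$ and $\fc$ is cuspidal \cite[Theorem 5.1]{dkconst}, and is congruent to $E$ modulo $\varpi$. The Deligne--Serre lemma gives a cuspidal eigenform with eigenvalues congruent to those of $E$. This eigenform is ordinary, and the family through it shows that $\fm$ is a proper ideal.
\end{proof}

\subsection{Quaternionic forms}

Put
\[ \Lambda_n = \Lambda/(\gamma^{p^n} - (\epsilon\omega^{-1})(\gamma)^{p^n}). \]
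The character $\theta_n = \bchi\epsilon^{-1} \colon G_F \to \Lambda_n^*$ is totally even and has finite order. We view it as a character of the group $Z$ of finite ideles of $F$, trivial on $F^*$. Choose $N \ge 1$ such that its conductor divides $\fn p^N$.

Let $Q$ be an auxiliary set, and let $\Sigma_Q$ be the maximal $p$-quotient of $\prod_{\fq \in Q} (\cO_F/\fq)^*$. Identify the finite adelic points of $B^*$ with those of $\GL_2$, and let $U = U_0(\fn p^N Q)$. Define a character $\Psi \colon ZU \to \Lambda_n[\Sigma_Q]^*$ by
\[ \Psi(zu) = \theta_n(z) \prod_{v \mid \fn p} \theta_{n,v}(u_{v,22}) \prod_{\fq \in Q} [u_{\fq,11}/u_{\fq,22}]. \]
It defines a local system on the Shimura set or curve $\mathrm{Sh}$ of $B^*$ of level $ZU$, regarded as an orbifold. Let $i = 0$ if $d$ is even and $i = 1$ if $d$ is odd, and put
\[ M_{Q,n} = H^i(\mathrm{Sh}, \Psi)_\fm. \]
Here $\fm$ is generated by $\fm_\Lambda$, the $T_\fl - 1 - \chi(\fl)$ for $\fl \nmid \fn pQ$, and the $U_v - 1$ for $v \mid \fn pQ$. Let $\T_{Q,n}$ be the $\Lambda_n[\Sigma_Q]$-algebra generated by these Hecke operators acting on $M_{Q,n}$.

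For odd $d$, let $M_{Q,n}^\pm$ be the eigenspaces of complex conjugation on the Tate twist $M_{Q,n}(1)$. For even $d$ it is convenient to put $M_{Q,n}^+ = M_{Q,n}^- = M_{Q,n}$. We omit $Q$ from the notation when it is empty.

The next proposition is standard at non-Eisenstein maximal ideals. We explain why it remains true here.

\begin{prop} \label{p:quat}
\begin{itemize}
\item[(1)] The space $M^\pm_{Q,n} \otimes_O \overline{\Q}_p$ is a direct sum of lines, one for each cuspidal Hilbert eigenform of weight $2$ with the given level and character that belongs to $\fm$. In particular $\T_{Q,n}$ is reduced.
\item[(2)] The module $M^\pm_{Q,n}$ is free over $\Lambda_n[\Sigma_Q]$. Its $\Sigma_Q$-coinvariants are isomorphic to $M^\pm_n$, and $M^\pm_{n+1} \otimes \Lambda_n \cong M^\pm_n$. These isomorphisms respect the Hecke operators away from $Q$.
\item[(3)] There is a perfect pairing $M^+_{Q,n} \times M^-_{Q,n} \to \Lambda_n[\Sigma_Q]$ for which the elements of $\T_{Q,n}$ are self-adjoint.
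\end{itemize}
\end{prop}

\begin{proof}
One-dimensional automorphic representations have eigenvalues of the form $\mu(\fl)(1 + \N\fl)$ for a character $\mu$. For odd $d$, so do $H^0$ and $H^2$ with coefficients in $\Psi \otimes \F$. None of these eigenvalue systems belongs to $\fm$, since $\chi \neq \omega^{\pm 1}$.

Part (1) now follows from the Jacquet--Langlands correspondence. Indeed, the forms are new at $\fn$ because $\theta_n$ has conductor $\fn$ away from $p$. The ordinary line at each $\fp \mid p$ is unique. At $\fq \in Q$, the residual Frobenius eigenvalues $1$ and $\chi(\fq)$ are distinct and $\N\fq \equiv 1$. The local representation is therefore a principal series, and the condition $U_\fq \equiv 1$ selects one line.

Since $\omega^2 \neq 1$, the group $B^*/F^*$ has no element of order $p$. The stabilizers of $\mathrm{Sh}$ thus have order prime to $p$. By the first paragraph, $H^i(\mathrm{Sh}, \Psi \otimes -)_\fm$ is an exact functor on finite $\Lambda_n[\Sigma_Q]$-modules. Hence $M_{Q,n}$ is free, and its formation commutes with change of coefficients. It is independent of $N$ by Hida's argument, since $U_\fp$ is invertible and lowers the level.

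It remains to remove a prime $\fq$ at which the level is $U_0(\fq)$ with trivial character. By Hensel's lemma, the Hecke polynomial at $\fq$ has a root $\beta \equiv \chi(\fq)$ in the Hecke algebra of the lower level. Consider pullback followed by $U_\fq - \beta$. Its composition with the trace is $\N\fq\, T_\fq - (\N\fq + 1)\beta \equiv 1 - \chi(\fq)$, which is a unit. The map is therefore a split injection, and the ranks agree because no form is Steinberg at $\fq$. This proves (2).

For (3), Poincar\'e duality pairs the cohomology of $\Psi$ perfectly with that of $\Psi^{-1}$. The Atkin--Lehner element, followed by the twist by $\theta_n^{-1} \circ \det$, identifies these two modules. It takes each Hecke operator to its adjoint. For odd $d$, complex conjugation reverses the orientation, and it commutes with this identification because $\theta_n$ is even.
\end{proof}

Put $M = \varprojlim M_n$, and define $M^\pm$ in the same way. The modules $M^\pm$ are free over $\Lambda$ of a common rank $\nu$. A polynomial in the Hecke operators kills $M^\pm$ exactly when it kills the eigenforms above almost all points of weight $2$, and the same is true of $\cS$. Hence $\T$ acts faithfully on $M^\pm$, and $\T = \varprojlim \T_n$. There are $\nu$ distinct eigenforms above each point of weight $2$, so
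\begin{equation} \label{e:rank}
\rank_\Lambda \T \ge \nu.
\end{equation}

\subsection{Galois representations}

\begin{prop} \label{p:galois}
Each eigenform $f$ occurring in $M_{Q,n}$ gives a homomorphism $\cD_Q \to \overline{\Z}_p$ that is nonzero on some $b_i$. These homomorphisms induce a surjection $\cD_{Q,0} \to \T_{Q,n}$. For $g$ in the inertia group at $\fq \in Q$, it sends $a(g)$ to the element of $\Sigma_Q$ attached to $g$ by class field theory. The resulting surjection $\cD_0 \to \T$ maps $J$ onto $I$.
\end{prop}

\begin{proof}
Let $\rho_f$ be the Galois representation of $f$. It is irreducible, and compatible with the local Langlands correspondence away from $p$ \cite{carayol}, \cite{taylor}. At $\fp \mid p$ it has an unramified quotient on which Frobenius acts by $U_\fp$ \cite{wilesrep}. Its residual semisimplification is $1 \oplus \chi$, so it factors through $\cG$.

Choose a stable lattice with a basis in which $\Delta$ acts by $\mathrm{diag}(1, \chi)$. The reduction is triangular. After rescaling one basis vector by a square root of a uniformizer, it is diagonal. At $v \mid \fn Q$, the local representation is a sum of two characters. These are distinguished by $\cG_v \cap \Delta$, so the local representation is diagonal in our basis. At $v \mid \fn$ inertia acts by $\mathrm{diag}(1, \chi)$. At $\fp \mid p$, the stable line is the $\chi$-eigenline of $\cG_\fp \cap \Delta$. Thus $\rho_f$ satisfies Definition~\ref{d:ring}, and some $b_i$ is nonzero by irreducibility.

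Local-global compatibility shows that $U_v$ and $\Sigma_Q$ act through values of $a$, as stated. Each $T_\fl$ is a value of $a + a'$. Conversely, $a(g)$ is the trace of $e_1 g$, where $e_1 \in O[\Delta]$ is the idempotent of the trivial character. By the Chebotarev density theorem, the image of $\cD_{Q,0}$ in $\prod_f \overline{\Z}_p$ is exactly $\T_{Q,n}$.

Modulo $J$ we have $a = 1$ and $a' = \bchi$, so the image of $J$ contains $I$. Modulo $I$ the trace is $1 + \bchi$, which takes the value $1$ on $e_1 g$. This gives the reverse inclusion.
\end{proof}

Suppose that $d$ is odd. After a twist by a power of the even character $\theta_n$, the Galois action on the \'etale cohomology $M_{Q,n}(1)$ has $f$-eigenspace $\rho_f$ \cite{carayol}. Take the off-diagonal blocks of the elements of $O[\cG]$ that define $b_i$ and $c_j$. They are $\T_{Q,n}$-linear maps
\begin{equation} \label{e:beta}
\beta_i \colon M_{Q,n}^- \to M_{Q,n}^+, \qquad \gamma_j \colon M_{Q,n}^+ \to M_{Q,n}^-, \qquad \gamma_j\beta_i = b_ic_j.
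\end{equation}

\section{Auxiliary primes} \label{s:primes}

Let $P$ be an $r \times r$ matrix of variables and $P'$ a $t \times s$ matrix of variables. Let $b$ and $c$ now denote the column vectors $(b_i)$ and $(c_i)$. Define
\[ \cD_\infty = \Lambda[[z_1, \dotsc, z_m, P, P', b, c]]/(Pb, \, P'c). \]
The $b_i$ have degree $1$, the $c_i$ have degree $-1$, and the other variables have degree $0$.

\begin{theorem} \label{t:primes}
There are integers $q, m \ge 0$ with
\begin{equation} \label{e:q}
q = m + r^2 + ts + d - 1
\end{equation}
that have the following property. For each $n \ge 1$ there is an auxiliary set $Q$ of $q$ primes, all of norm congruent to $1$ modulo $p^n$, and a graded surjection of $\Lambda$-algebras $\cD_\infty \to \cD_Q$ that sends $b_i$ to $b_i$ and $c_i$ to $c_i$.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Heisenberg cochains}

Since $\chi$ has order prime to $p$ and is not a power of $\omega$, there is $\delta \in G_F$ that fixes $\mu_{p^\infty}$ and satisfies $\chi(\delta) \neq 1$. Choose cocycles $y_1, \dotsc, y_r$ and $y'_1, \dotsc, y'_t$ that vanish at $\delta$ and represent bases of $W$ and $W'$. Let $\alpha$ run over the $r^2 + ts$ pairs $(x_i, y_j)$ and $(x'_i, y'_j)$.

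For $\alpha = (x, y)$, the class $x \cup y \in H^2(G_F, \F(\omega))$ is locally trivial everywhere. Indeed, at a place of $S$ one of the two classes is trivial, and elsewhere both are unramified. By the Hasse principle for the Brauer group, there is a continuous cochain $f_\alpha$ with $df_\alpha = -x \cup y$. Explicitly,
\begin{equation} \label{e:f}
f_\alpha(gh) = f_\alpha(g) + \omega(g)f_\alpha(h) + x(g)\cdot g\,y(h).
\end{equation}

Choose a finite set $S' \supset S$ such that every $f_\alpha$ factors through $G_{S'}$. Let $w_1, \dotsc, w_e$ be cocycles representing a basis of $H^1(G_{S'}, \F(\omega))$, and put $q = r^2 + ts + e$. The functions $f_\alpha$ and $w_k$ are additive on the powers of $\delta$. Replacing $\delta$ by $\delta^p$, we may assume that they vanish at $\delta$. None of these choices depends on $n$.

Now put $K = H(\mu_{p^n})$. Let $\cN \subset G_K$ be the common kernel of the $x_i, x'_i, y_j, y'_j$. By (\ref{e:f}), each $f_\alpha$ restricts to a homomorphism on $\cN$.

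\begin{lemma} \label{l:indep}
The $q$ functions $f_\alpha$ and $w_k$ are linearly independent over $\F$ on $\cN$.
\end{lemma}

\begin{proof}
For a nontrivial character $\eta$ of the abelian group $\Gal(K/F)$, restriction embeds $H^1(G_F, \F(\eta))$ in the $\eta$-eigenspace of $\Hom(G_K, \F)$. The characters $\chi^{-1}$, $\chi$, $\chi\omega$, $\chi^{-1}\omega$ are distinct, since the first two are odd, the last two are even, and $\chi^2 \neq 1$. The homomorphisms $x_i, x'_i, y_j, y'_j$ on $G_K$ are therefore linearly independent.

For $g, h \in G_K$, the commutator $[g,h]$ lies in $\cN$. Each $w_k$ vanishes on it, and (\ref{e:f}) gives
\[ f_\alpha([g,h]) = x(g)y(h) - x(h)y(g). \]
These alternating forms are linearly independent. So no $f_\alpha$ occurs in a linear relation.

Finally, suppose that a linear combination $w$ of the $w_k$ vanishes on $\cN$. Then $w|_{G_K}$ lies in the $\omega$-eigenspace of $\Hom(G_K/\cN, \F)$. The characters occurring in this last space are $\Gal(\F/\F_p)$-conjugates of the four characters above. None of them is $\omega$, by (H2). Hence $w$ is a coboundary, and the combination is trivial.
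\end{proof}

\subsection{The choice of primes}

By Lemma~\ref{l:indep}, there are $g_1, \dotsc, g_q \in \cN$ at which the values of the $f_\alpha$ and $w_k$ form an invertible matrix. Fix a finite quotient of $G_{S'}$ that surjects onto $\Gal(K/F)$ and through which all our cochains factor. Choose distinct primes $\fq_1, \dotsc, \fq_q \notin S'$ with Frobenius elements $\sigma_{\fq_i}$ that map to $\delta g_i$ in this quotient. Let $Q$ be the set of these primes. Then:
\begin{itemize}
\item $\N\fq \equiv 1 \pmod{p^n}$ and $\chi(\fq) \neq 1$ for every $\fq \in Q$;
\item the $y_j$ and $y'_j$ vanish on the decomposition group containing $\sigma_\fq$;
\item the $q \times q$ matrix with entries $f_\alpha(\sigma_\fq)$ and $w_k(\sigma_\fq)$ is invertible.
\end{itemize}
By the last property, no nonzero class of $H^1(G_{S'}, \F(\omega))$ is trivial at all primes of $Q$. The dual Selmer group of $\ft_Q$ is therefore zero, and the Greenberg--Wiles formula gives
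\begin{equation} \label{e:tq}
\dim \ft_Q = q - d + 1.
\end{equation}

For $\lambda \in H^1(G_\fq, \F)$, define $\partial_\fq\lambda \in \F$ by requiring that
\[ \inv_\fq(\lambda \cup w) = \partial_\fq\lambda \cdot w(\sigma_\fq) \]
for all unramified $w \in H^1(G_\fq, \F(\omega))$. By Poitou--Tate duality \cite[(8.6.10)]{nsw}, a vector $(u_\fq) \in \F^Q$ equals $(\partial_\fq\lambda)$ for some $\lambda \in \ft_Q$ that is trivial at all places of $S'$, provided that $\sum_\fq u_\fq w_k(\sigma_\fq) = 0$ for every $k$. Using the invertible matrix again, we find $\lambda_\alpha \in \ft_Q$, trivial at all places of $S'$, such that
\begin{equation} \label{e:dual}
\sum_{\fq \in Q} \partial_\fq\lambda_\alpha \cdot f_{\alpha'}(\sigma_\fq) = \begin{cases} 1 & \text{if } \alpha = \alpha', \\ 0 & \text{if } \alpha \neq \alpha'. \end{cases}
\end{equation}
In particular the $\lambda_\alpha$ are linearly independent.

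\subsection{The relations}

Let $A_0 = \F \oplus \bigoplus_\alpha \F \varepsilon_\alpha$, where all products of the $\varepsilon_\alpha$ are zero. The diagonal representation with $a = 1 + \sum_\alpha \lambda_\alpha\varepsilon_\alpha$ gives a surjection $\pi \colon \cD_{Q,0} \to A_0$. Write $\varepsilon_{ij}$ and $f_{ij}$ for the objects indexed by $\alpha = (x_i, y_j)$, and $\varepsilon'_{ij}$ for the element indexed by $(x'_i, y'_j)$.

\begin{lemma} \label{l:relations}
For every $j$ we have
\[ \sum_i \varepsilon_{ij}b_i = 0 \ \text{ in } \cD_{Q,1} \otimes_\pi A_0, \qquad \sum_i \varepsilon'_{ij}c_i = 0 \ \text{ in } \cD_{Q,-1} \otimes_\pi A_0. \]
\end{lemma}

\begin{proof}
The function $g \mapsto b(g)/a'(g)$ with values in $\cD_{Q,1} \otimes_\pi A_0$ is a cocycle for the character $a/a' = \chi^{-1}a^2$. It is congruent to $\sum_i x_ib_i$ modulo the $\varepsilon_\alpha$. Let $\ell$ be an $\F$-linear functional on $\cD_{Q,1} \otimes_\pi A_0$. The cochain $\xi = \ell(b/a')$, with values in $\F(\chi^{-1})$, then satisfies
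\[ d\xi = -2\sum_{\alpha, i} \ell(\varepsilon_\alpha b_i) \, \lambda_\alpha \cup x_i. \]
It follows that
\[ \zeta = \xi \cup y_j + 2\sum_{\alpha, i} \ell(\varepsilon_\alpha b_i) \, \lambda_\alpha \cup f_{ij} \]
is a $2$-cocycle with values in $\F(\omega)$. We compute its invariant at each finite place $v$.

If $v \notin S' \cup Q$, then all the cochains are unramified and the invariant is zero. If $v \in S'$, then every $\lambda_\alpha$ vanishes on $G_v$. So $\xi$ is a cocycle on $G_v$, and $\zeta$ restricts to $\xi \cup y_j$. For $v \mid p$ this is zero because $b$ vanishes on $\cG_v$. For $v \mid \fn$ the class of $y_j$ is zero. At the other places of $S'$ both classes are unramified.

At $\fq \in Q$, the cocycle $y_j$ vanishes and $f_{ij}$ is an unramified homomorphism. The reciprocity law and (\ref{e:dual}) now give
\[ 0 = \sum_{\fq \in Q} \inv_\fq \zeta = 2\sum_{\alpha, i} \ell(\varepsilon_\alpha b_i) \sum_{\fq \in Q} \partial_\fq\lambda_\alpha \cdot f_{ij}(\sigma_\fq) = 2\,\ell\Big(\sum_i \varepsilon_{ij}b_i\Big). \]
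As $\ell$ is arbitrary, the first relation follows.

For the second relation, use the cocycle $c/a$ for the character $\chi a^{-2}$, together with $y'_j$. The factor $2$ becomes $-2$. The invariants at $v \mid p$ now vanish because $y'_j$ is trivial there. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:primes}]
The $b_i$ generate $\cD_{Q,1}$ over $\cD_{Q,0}$. By Lemma~\ref{l:relations}, there are thus $P_{ji} \in \cD_{Q,0}$ with $\pi(P_{ji}) = \varepsilon_{ij}$ and $\sum_i P_{ji}b_i = 0$. Likewise there are $P'_{ji}$ with $\pi(P'_{ji}) = \varepsilon'_{ij}$ and $\sum_i P'_{ji}c_i = 0$.

These $r^2 + ts$ elements have linearly independent images in $A_0$, and hence in $\ft_Q^\vee$. Complete them to a basis by elements $z_1, \dotsc, z_m$ of degree $0$. Equation (\ref{e:q}) follows from (\ref{e:tq}). The resulting map $\cD_\infty \to \cD_Q$ is surjective by (\ref{e:cotangent}).
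\end{proof}

\section{The generic ring} \label{s:ring}

In this section $A$ is a complete regular local ring with residue field $\F$, and $r \ge 1$. We study the graded ring
\[ C = A[P, P', b, c]/(Pb, \, P'c). \]
Recall that $s = t + d$.

\subsection{A resolution}

Let $\Pi = \PP^{r-1}_A \times_A \PP^{s-1}_A$, with homogeneous coordinates $b$ and $c$. Let $\cW$ be the total space of $\cO(-1,-1)$ over $\Pi \times_A \Spec A[P,P']$, and let $u \in H^0(\cW, \cO(-1,-1))$ be the tautological section. Let $\cY \subset \cW$ be the zero scheme of the section $(Pb, P'c)$ of $\cO(1,0)^r \oplus \cO(0,1)^t$.

These equations are linear in $P$ and $P'$, of constant rank $r + t$. So $\cY$ is a vector bundle over $\Pi$. It is regular and irreducible, with
\[ \dim \cY = \dim A + r^2 + ts + d - 1. \]
By adjunction, its canonical bundle is
\begin{equation} \label{e:canonical}
\cO(1-r, 1-s) \otimes \cO(r, t) = \cO(1, 1-d).
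\end{equation}

The functions $b_ic_ju$ define a projective morphism $\cY \to \Spec C_0$. Let $\cE \subset \cY$ be the divisor $u = 0$. The morphism maps $\cY \setminus \cE$ isomorphically onto the open set $\cU$ where some $b_ic_j$ is invertible. For $j \ge 0$, put
\[ R_j = H^0(\cY, \cO(j, 0)), \qquad R = R_0. \]
Then $R$ is a normal domain of the same dimension as $\cY$.

\begin{prop} \label{p:ring}
\begin{itemize}
\item[(1)] For $j \ge 0$, the higher cohomology of $\cO(j,0)$ on $\cY$ vanishes. The map $C_j \to R_j$ is surjective for $j = 0$ and bijective for $j \ge 1$.
\item[(2)] For $0 \le j \le d$, the $R$-module $R_j$ is maximal Cohen--Macaulay of rank one. The canonical module of $R$ is $R_d$.
\item[(3)] The kernel $\mathfrak{K}$ of $C_0 \to R$ is the annihilator of $C_1$. Its image in $C_0/(b_ic_j) = A[P,P']$ is $(\det P)$. If $r = 1$, then $R$ is a complete intersection.
\end{itemize}
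\end{prop}

\begin{proof}
The Koszul complex resolves $\cO_\cY(j,0)$ by sums of the sheaves $\cO_\cW(j-k, -k')$, placed in degree $-k-k'$, with $0 \le k \le r$ and $0 \le k' \le t$. The cohomology of such a sheaf is
\[ \bigoplus_{n \ge 0} H^*(\PP^{r-1}, \cO(j - k + n)) \otimes H^*(\PP^{s-1}, \cO(n - k')) \otimes A[P,P']. \]
Since $k' < s$, the second factor has only an $H^0$, and only when $n \ge k'$. The first factor is the space of polynomials of degree $j-k+n$, unless $j - k + n \le -r$. The only nonzero exceptional term thus has $j = 0$, $k = r$ and $n = k' = 0$. It lies in total degree $-1$.

The remaining terms form the part of degree $j$ of the Koszul complex of $(Pb, P'c)$ over $A[P,P',b,c]$. All terms lie in total degree at most $0$, and (1) follows.

For (2), multiplication by $u^{d-1}$ gives an injection
\[ \cO_\cY(d-j, 0) \longrightarrow \cO_\cY(1-j, 1-d). \]
Its cokernel is filtered by the sheaves $\cO_\cE(d-j-l, -l)$ with $1 \le l \le d-1$. These have Koszul resolutions on $\Pi \times_A \Spec A[P,P']$ by line bundles whose second degree lies between $1-s$ and $-1$. They therefore have no cohomology. By (1), for $j \le d$ the cohomology of $\cO_\cY(1-j, 1-d)$ is $R_{d-j}$, in degree $0$.

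By (\ref{e:canonical}) and Grothendieck duality for $\cY \to \Spec R$, the dual of $R_j$ with respect to the dualizing complex of $R$ is thus $R_{d-j}[\dim R]$ for $0 \le j \le d$. This proves (2).

For (3), note that $C_1 = R_1$ is a nonzero torsion-free $R$-module. So its annihilator is $\mathfrak{K}$, and in particular $\det P \in \mathfrak{K}$. Modulo the $b_ic_j$, the module $C_1$ becomes $\coker P$, whose annihilator is the prime ideal $(\det P)$. If $r = 1$, then $R \cong C_1$ is the quotient of the polynomial ring $A[P', b_1c_1, \dotsc, b_1c_s]$ by $t$ equations, and it has codimension $t$.
\end{proof}

\subsection{Line bundles}

From now on we replace $C_0$ by its completion at the maximal ideal generated by $\fm_A$, the entries of $P$ and $P'$, and the $b_ic_j$. We make the same base change in $C_j$, $R_j$, $\cY$, $\cE$ and $\cU$, keeping the notation. By excellence, $\cY$ and $\cE$ remain regular and $R$ remains a normal domain. Proposition~\ref{p:ring} remains valid after this flat base change. By part (3), the complement of $\cU$ in $\Spec R$ has codimension $d \ge 2$.

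\begin{lemma} \label{l:pic}
The group $\Pic(\cU)$ is torsion-free. A maximal Cohen--Macaulay $R$-module of rank one restricts to a line bundle on $\cU$, and is determined by that restriction.
\end{lemma}

\begin{proof}
Such a module is reflexive, $R$ is normal, and $\cU$ is regular with complement of codimension at least $2$. This gives the second statement.

The reduced closed fiber of $\cY \to \Spec R$ is the zero section $\Pi_\F$. Let $\mathcal{J}$ be its ideal sheaf. Each $\mathcal{J}^n/\mathcal{J}^{n+1}$ is a finite sum of symmetric powers of the dual of the vector bundle $\cY_\F \to \Pi_\F$. These have no $H^1$, by Proposition~\ref{p:ring}(1) with $A = \F$ and $j = 0$. A trivialization of a line bundle on $\Pi_\F$ therefore lifts to all thickenings, and then to $\cY$ by the theorem on formal functions. Hence $\Pic(\cY) = \Pic(\Pi_\F)$.

The divisor $\cE$ is regular and has connected closed fiber, so it is irreducible. Its class is $\cO(-1,-1)$. Thus $\Pic(\cU)$ is $\Z$ if $r > 1$, and is trivial if $r = 1$.
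\end{proof}

\section{Patching} \label{s:patching}

If $r = 0$, then $X = 0$, and $\T = 0$ by Proposition~\ref{p:galois}. Theorems~\ref{t:1} and~\ref{t:2} are then trivial. So assume that $r \ge 1$. Then $\nu \ge 1$ by Proposition~\ref{p:nonzero}.

We apply \S\ref{s:ring} with $A = \Lambda[[z_1, \dotsc, z_m]]$. The completed module $C_j$ is then $\cD_{\infty, j}$. Put
\[ \Lambda_\infty = \Lambda[[\tau_1, \dotsc, \tau_q]], \qquad \fa = (\tau_1, \dotsc, \tau_q). \]
By (\ref{e:q}) we have $\dim R = q + 2 = \dim \Lambda_\infty$.

\subsection{The patched modules}

\begin{prop} \label{p:patch}
There exist a local $\Lambda$-algebra homomorphism $\Lambda_\infty \to \cD_{\infty,0}$, a graded surjection $\varphi \colon \cD_\infty \to \cD$ that kills $\fa$, and $R$-modules $M_\infty^\pm$ with the following properties.
\begin{itemize}
\item[(1)] Each $M_\infty^\pm$ is free of rank $\nu$ over $\Lambda_\infty$. We have $M_\infty^\pm/\fa M_\infty^\pm \cong M^\pm$, compatibly with a surjection $R \to \T$ induced by $\varphi$.
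\item[(2)] There is an isomorphism of $R$-modules $M_\infty^+ \cong \Hom_{\Lambda_\infty}(M_\infty^-, \Lambda_\infty)$.
\item[(3)] If $d$ is even, then $M_\infty^+ = M_\infty^-$. If $d$ is odd, there are $R$-linear maps $\beta_i \colon M_\infty^- \to M_\infty^+$ and $\gamma_j \colon M_\infty^+ \to M_\infty^-$ with $\gamma_j\beta_i = b_ic_j$.
\end{itemize}
\end{prop}

\begin{proof}
For each $n$, let $Q_n$ and $\varphi_n \colon \cD_\infty \to \cD_{Q_n}$ be given by Theorem~\ref{t:primes}. The ideal $\mathfrak{K}$ kills every $b_i$. By Proposition~\ref{p:galois} it therefore vanishes at every eigenform, and so maps to zero in the reduced ring $\T_{Q_n,n}$. Thus $R$ acts on $M^\pm_{Q_n,n}$.

Choose an inertia element $h_i$ at the $i$th prime of $Q_n$ whose image generates the corresponding factor of $\Sigma_{Q_n}$. Send $\tau_i$ to a lift of $a(h_i) - 1$ in $\cD_{\infty,0}$. This lift maps to zero in $\cD$. The resulting action of $\Lambda_\infty$ on $M^\pm_{Q_n,n}$ is through a surjection $\Lambda_\infty \to \Lambda_n[\Sigma_{Q_n}]$. The kernels of these surjections tend to zero as $n \to \infty$.

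Fix bases of $M^\pm$. By Proposition~\ref{p:quat}, their images in $M_n^\pm$ lift to bases of $M^\pm_{Q_n,n}$ over $\Lambda_n[\Sigma_{Q_n}]$. Write down the matrices of a finite set of topological generators of $R$, of the pairing, and of the maps (\ref{e:beta}). Lift their entries to $\Lambda_\infty$. Record also the images of the $\tau_i$ in $\cD_{\infty,0}$, and the images in $\cD$ of the variables of $\cD_\infty$.

These data lie in a compact metrizable space, so they converge along a subsequence. The identities they satisfy pass to the limit. So do the perfectness of the pairing and the surjectivity of the map to $\cD$, since both can be tested in a fixed finite quotient.
\end{proof}

\subsection{The structure theorem}

\begin{theorem} \label{t:main}
The map $R/\fa R \to \T$ is an isomorphism, and $R_j/\fa R_j \cong \cD_j$ for $1 \le j \le d$. There are isomorphisms of $\T$-modules
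\[ \cS \cong \cD_d, \qquad M \cong \cD_{d/2} \quad (d \text{ even}), \qquad M^\pm \cong \cD_{(d \pm 1)/2} \quad (d \text{ odd}). \]
\end{theorem}

\begin{proof}
The image of $R$ in $\End_{\Lambda_\infty}(M_\infty^\pm)$ contains $\Lambda_\infty$ and is finite over it. It thus has dimension $q + 2$. Since $R$ is a domain of that dimension, $R$ acts faithfully and is finite over $\Lambda_\infty$. By Proposition~\ref{p:ring}(2), the modules $R_0, \dotsc, R_d$ are free over the regular ring $\Lambda_\infty$, of a common rank $\nu'$. Using (\ref{e:rank}) we find
\[ \nu = \nu' \cdot \rank_R M_\infty^\pm \ \ge \ \nu' \ \ge \ \rank_\Lambda \T \ \ge \ \nu. \]
Hence $\nu' = \nu$, the surjection $R/\fa R \to \T$ is an isomorphism, and $M_\infty^\pm$ has rank one over $R$.

Let $1 \le j \le d$. Since $R_j = \cD_{\infty,j}$, the map $\varphi$ gives a surjection $R_j/\fa R_j \to \cD_j$ of $\T$-modules. Its source is free of rank $\nu$ over $\Lambda$. By Proposition~\ref{p:galois}, each of the $\nu$ eigenforms above a point of weight $2$ gives a map $\cD_j \to \overline{\Q}_p$ that is nonzero on some $b_i^j$. These maps are equivariant for distinct characters of $\T$, so they are linearly independent. There are infinitely many points of weight $2$, so $\rank_\Lambda \cD_j \ge \nu$. The surjection is therefore an isomorphism.

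The canonical module of $R$ is $\Hom_{\Lambda_\infty}(R, \Lambda_\infty)$. By (\ref{e:duality}) and Proposition~\ref{p:ring}(2),
\[ \cS \cong \Hom_\Lambda(R/\fa R, \Lambda) \cong R_d/\fa R_d \cong \cD_d. \]

The modules $M_\infty^\pm$ are maximal Cohen--Macaulay of rank one. Let $\cM^\pm$ be the corresponding line bundles on $\cU$. Proposition~\ref{p:patch}(2) says that $M_\infty^+ \cong \Hom_R(M_\infty^-, R_d)$. Hence
\begin{equation} \label{e:product}
\cM^+ \otimes \cM^- \cong \cO(d, 0).
\end{equation}
If $d$ is even, then $\cM^+ = \cM^-$, and Lemma~\ref{l:pic} gives $M_\infty^\pm \cong R_{d/2}$.

Suppose that $d$ is odd. Where $b_ic_j$ is invertible, $\beta_i$ and $\gamma_j$ are isomorphisms of line bundles. There $\beta_{i'} = (b_{i'}/b_i)\beta_i$ for all $i'$, as one sees by composing with $\gamma_j$. The local maps $x \otimes b_i \mapsto \beta_i(x)$ therefore glue to an isomorphism $\cM^- \otimes \cO(1,0) \cong \cM^+$. Together with (\ref{e:product}) and Lemma~\ref{l:pic}, this gives $M_\infty^\pm \cong R_{(d \pm 1)/2}$. In both cases we conclude by reducing modulo $\fa$.
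\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:1} and~\ref{t:2}]
The ideal $J$ maps onto $I$ by Proposition~\ref{p:galois}. Combine Theorem~\ref{t:main} with Lemma~\ref{l:sym}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
Let $\overline{P}$ be the image of $P$ under $\cD_{\infty,0} \to \cD_0/J = \Lambda$. This map kills $\fa$ and all the $b_ic_j$. Since $\cD_1 = R_1/\fa R_1$, we obtain $X = \cD_1/J\cD_1 \cong \coker \overline{P}$. So $\chr(X) = (\det \overline{P})$. The isomorphism $R/\fa R \to \T$ factors through $\cD_0/\varphi(\mathfrak{K})$, which is therefore equal to $\T$. Proposition~\ref{p:ring}(3) now gives $\T/I \cong \Lambda/(\det \overline{P})$.

The ring $\T$ is free over $\Lambda$, so it is Cohen--Macaulay with canonical module $\cS$. Its type is
\[ \dim_\F \cS/\fm\cS = \dim_\F \Sym^d(\F^r) = \binom{r+d-1}{d}. \]
This equals $1$ exactly when $r = 1$. In that case $R$ is a complete intersection, and $\T$ is its quotient by a regular sequence.
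\end{proof}

\begin{remark}
Large values of $r$ do occur. Let $F'/F$ be cyclic of degree $p$, and ramified at $k$ primes not dividing $p$ that split completely in $H$. The restriction of $\chi$ to $G_{F'}$ again satisfies (H1) and (H2). The units of $HF'$ have trivial $\chi^{-1}$-component, so genus theory gives $r \ge k$ over $F'$. The Cohen--Macaulay type of $\T$ is thus unbounded among fields of degree $pd$.
\end{remark}

\subsection{Class groups and tame kernels}

Put $\psi = \chi\omega^{-1}$, and let $L$ be the totally real field that it cuts out. The module $M_0$ is the Eisenstein component of the quaternionic cohomology of weight $2$, level $\fn p$ and character $\psi$.

\begin{corollary} \label{c:special}
We have
\[ \cS/(I, \gamma - 1)\cS \cong \Sym^d_O \big( (\Cl(H) \otimes O)^{\chi^{-1}} \big). \]
With $j = d/2$ for even $d$ and $j = (d \pm 1)/2$ for odd $d$, we have
\[ M_0^\pm/IM_0^\pm \cong \Sym^j_O \big( (K_2(\cO_L) \otimes O)^{\psi^{-1}} \big), \qquad \dim_\F M_0^\pm/\fm M_0^\pm = \binom{r+j-1}{j}. \]
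\end{corollary}

\begin{proof}
Symmetric powers commute with base change. In view of Lemma~\ref{l:selmer} and Theorems~\ref{t:1} and~\ref{t:2}, it remains only to identify $X \otimes_\Lambda \Lambda_0$. By Lemma~\ref{l:selmer}, its Pontryagin dual is $H^1_0((O[1/p]/O)(\psi^{-1}\epsilon^{-1}))$. The character $\chi$ is nontrivial at every place of $S$. Poitou--Tate duality therefore gives
\[ X \otimes_\Lambda \Lambda_0 \cong H^2(G_S, O(\psi)(2)). \]
By Tate's theorem \cite{tate}, this is $(K_2(\cO_{L,S}) \otimes O)^{\psi^{-1}}$. The quotient $K_2(\cO_{L,S})/K_2(\cO_L)$ is the sum of the multiplicative groups of the residue fields above $S$. Those above $p$ have order prime to $p$. Those above $\fn$ have no $\psi^{-1}$-component, since $\psi$ is ramified there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:4}]
Put $\chi = \psi\omega$. At each $\fp \mid p$, the character $\psi$ is unramified and nontrivial, while $\omega$ has order $p - 1 \ge 4$ on inertia. So (H1) and (H2) hold. The quotient in the theorem is supported at $\fm$, and hence equals $M_0/IM_0$. Apply Corollary~\ref{c:special} with $d = 2$.
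\end{proof}

\end{document}
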